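\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\bW}{\mathbb W}
\newcommand{\bL}{\mathbb L}
\newcommand{\bH}{\mathbf H}
\newcommand{\tH}{\widetilde{\mathbf H}}
\newcommand{\bB}{\mathbf B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\nh}{\mathrm{nh}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
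\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\GL}{GL}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainresult}{Main Result}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Differential operators on arbitrary Shimura varieties]{Differential operators and $p$-adic families of automorphic forms on arbitrary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Eischen, Fintzen, Mantovan, and Varma proved congruences between Maass--Shimura operators on unitary groups of rank $n$, at completely split primes $p>n$, and used them to interpolate these operators $p$-adically. Graham, van Hoften, and Howe have extended the interpolation to Shimura varieties of Hodge type at odd unramified primes. Both arguments depend on abelian schemes over smooth integral models.

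We prove the interpolation theorem for Shimura varieties of every type, including $E_6$ and $E_7$, at every prime at which there are ordinary points. The prime may be $2$, and the group need not be unramified or even quasi-split there. We compute the norms of the operators, so the congruences are best possible. When there are no ordinary points but the group is quasi-split, we interpolate the operators over locally analytic weights, except for a Pfaffian operator on outer forms of type $D_{2k}$. The proofs take place on the generic fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and context}

\subsubsection{From modular forms to unitary groups}
The $k$-th power of $q\frac{d}{dq}$ multiplies the $n$-th Fourier coefficient of a modular form by $n^k$. Congruent exponents therefore give congruent operators. Katz extended this to Hilbert modular forms and made it the basis of his $p$-adic $L$-functions for CM fields \cite{Ka}.

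Most Shimura varieties have no $q$-expansions. For unitary groups of rank $n$ and any signature, Eischen, Fintzen, Mantovan, and Varma worked instead with Serre--Tate expansions \cite{EFMV}. Assuming that $p>n$ splits completely in the CM field, they attached to each symmetric weight $\kappa$ an operator $\Theta^\kappa$ on Hida's space of $p$-adic automorphic forms. They gave sufficient conditions for $\Theta^\kappa\equiv\Theta^{\kappa'}\bmod p^e$, and so defined $\Theta^\kappa$ for $p$-adic $\kappa$.

\subsubsection{Later developments}
Unitary groups at non-split unramified primes were studied by de Shalit and Goren \cite{dSG} and by Eischen and Mantovan \cite{EM}. Liu, Zhang, and Zhang treated Shimura curves by means of Lubin--Tate groups \cite{LZZ}. Howe explained the congruences on the modular curve by an action of $\widehat{\mathbb G}_m$ on the Igusa tower \cite{Ho}.

The most general result, and the closest to ours, is that of Graham, van Hoften, and Howe \cite{GvHH}. For a datum of Hodge type and an odd prime at which the group is unramified, they construct an action of a formal group on the $\mu$-ordinary Igusa tower. In the ordinary case it interpolates all the Maass--Shimura operators. In the $\mu$-ordinary case it interpolates the rank one operators, which come from the center of a unipotent radical.

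These constructions start from an integral model carrying a $p$-divisible group. For exceptional Shimura varieties, Bakker, Shankar, and Tsimerman \cite{BST} and Madapusi and Youcis \cite{MY} construct canonical integral models and canonical lifts at sufficiently large primes. We show here that the congruences can be proved with no such model.

\subsection{Main results and connections with earlier work}
Let $(G,\cX)$ be a Shimura datum, with the usual normalization of the center (Section \ref{notation}). Let $p$ be any prime, and fix a place $v\mid p$ of the reflex field $E$. Call $p$ \emph{ordinary} if the conjugacy class of Hodge cocharacters has a member defined over $\Q_p$. For $G$ quasi-split at $p$, this means that $E_v=\Q_p$.

We define the Igusa tower $\Ig$ as a set of points on the Shimura variety of infinite level at $p$, singled out by their Galois representations. Automorphic forms give bounded functions on $\Ig$. The space $V$ of $p$-adic automorphic forms is a uniform closure of holomorphic forms. It is a Banach space over the completion $C$ of $\Qpb$.

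\subsubsection{Three main results}
At an ordinary prime, the Maass--Shimura operators form the algebra $\Sym\fu_C$, where $\fu$ is the abelian nilradical of a parabolic subalgebra of $\Lie G_{\Q_p}$. We fix a lattice $\Lambda\subset\fu$ and regard the operators as polynomial functions on the dual lattice $\Lambda^\vee$.

\begin{mainresult}[Theorem \ref{ordinary}, Corollaries \ref{families} and \ref{unitary}]\label{MR1}
For every Shimura datum and every ordinary prime, the Maass--Shimura operators extend uniquely to a continuous action of the algebra $\Cont(\Lambda^\vee,C)$ on $V$. The norm of the operator $\phi$ is exactly $\sup|\phi|$.

If $G$ is quasi-split at $p$, one obtains operators $\Theta^\kappa$ for classical and $p$-adic symmetric weights $\kappa$, which shift weights by $\kappa$. For classical weights, with corresponding polynomials $\phi_\kappa$,
\[
\Theta^\kappa\equiv\Theta^{\kappa'}\bmod p^e\iff \phi_\kappa(\xi)\equiv\phi_{\kappa'}(\xi)\bmod p^e\ \text{ for all }\xi\in\Lambda^\vee .
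\]
\end{mainresult}

For example, on the tube domain of type $E_7$ over $\Q$ whose group is split at all finite places, this gives three-variable families at every prime. For unitary groups it removes the hypotheses on $p$ in \cite{EFMV}, other than the existence of ordinary points. It also shows that the sufficient conditions found there are necessary.

The second result has no hypothesis on $p$. Choose any maximal torus $T\subset G_{\Q_p}$ and any cocharacter $\mu$ of $T$ in the Hodge--Tate class. This choice determines a subgroup $Q=MU$ of $G_{\Q_p}$ and a nonempty Igusa tower (Section \ref{setup}). The ordinary and $\mu$-ordinary towers are special cases.

\begin{mainresult}[Corollary \ref{expansion} and Theorem \ref{action}]\label{MR2}
Let $\fa\subset\Lie U$ be an abelian subalgebra normalized by $Q$, and let $\Lambda\subset\fa$ be a lattice. There is a $p$-divisible formal group $H$ over $\cO_C$ with Tate module $\Lambda$ such that every $f\in V$ has, at every $y\in\Ig$, an expansion $f_y\in\cO(H)[1/p]$ with coefficients bounded by $\|f\|$. The Maass--Shimura operators in the directions of $\fa$ act on these expansions as the invariant differential operators of $H$. Their action on $V$ extends to the Banach algebra dual to $\cO(H)$.
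\end{mainresult}

\begin{mainresult}[Theorem \ref{nonordinary}]\label{MR3}
Suppose that $G$ is quasi-split at $p$ and that no simple factor of $G^{\mathrm{ad}}_{\Q_p}$ is an outer form of type $D_{2k}$. Then the operators $\Theta^\kappa$, for all symmetric weights $\kappa$, are bounded on the completed space of nearly holomorphic forms on the $\mu$-ordinary tower. After $p$-depletion they interpolate to operators of locally analytic weight.
\end{mainresult}

\subsubsection{Methods}
The main difficulty is to bound the Taylor coefficients of an automorphic form without a model to supply integrality. We continue the Taylor series analytically to the whole open unit polydisc and then apply the maximum principle.

The continuation uses a Hecke operator at $p$ in the role of Frobenius, much as in Dwork's argument for the convergence of horizontal sections. Its orbit through a point of $\Ig$ is bounded, and so accumulates at a classical point. Near that point, Shimizu's $p$-adic monodromy theorem \cite{Sh} lets us recognize the pullback of the tower of Shimura varieties as a Kummer covering. The Hecke operator contracts any closed subdisc into this one neighborhood.

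Three ideas are taken from \cite{Ho,GvHH}: the description of Maass--Shimura operators as vector fields on a torsor, the use of the algebra dual to a formal group, and the identification of torsion points with Hecke operators. We also depend on the comparison theorems of \cite{LZ,DLLZ}.

\begin{rmk}
We do not obtain every operator at every prime. On an outer factor of type $D_{2k}$ at a non-ordinary prime, our proof can miss the generator of top degree. If $p$ is not ordinary and $G_{\Q_p}$ is not quasi-split, we obtain only the operators of Main Result \ref{MR2}. We do not consider overconvergence, or the Eisenstein measure of \cite{EFMV}.
\end{rmk}

\subsection{Structure of the paper}
Section \ref{setup} defines the Igusa tower and shows that it is nonempty and bounded. Section \ref{diffops} introduces the differential operators and the spaces of $p$-adic forms. Section \ref{local} constructs the expansions. Section \ref{main} deduces the action of the dual algebra and computes norms. Section \ref{fam} treats weights and families.

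\subsection{Notation and conventions}\label{notation}
As is customary for automorphic local systems, we assume that the connected center of $G$ has the same split rank over $\Q$ and over $\mathbb R$. This holds for data of Hodge type and for adjoint data, and is achieved in general by dividing by a central torus. We fix a neat compact open subgroup $K^p\subset G(\mathbb A_f^p)$, a prime $\ell\ne p$, and an isomorphism $\mathbb C\cong\Qpb$ inducing $v$.

The letter $L$ denotes a sufficiently large finite extension of $\Q_p$, with absolute Galois group $\Gamma_L$ and inertia group $I_L$. A \emph{classical point} is a $\Qpb$-point. We fix a generator of $\Z_p(1)$ and write $t\in B_\dR^+$ for its logarithm. The cyclotomic character has Hodge--Tate weight $1$. Two operators are congruent modulo $p^e$ if their difference has norm at most $p^{-e}$.

\section{Background and setup}\label{setup}

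\subsection{Automorphic local systems}
For $K\subset G(\Q_p)$ compact open, let $S_K$ be the Shimura variety of level $K^pK$. The group $G(\Q_p)$ acts on the right on $S_\infty=\varprojlim S_K$, and $S_\infty\to S_K$ is a $K$-torsor.

A representation $W$ of $G_{\Q_p}$ gives a Hecke equivariant local system $\bW=S_\infty\times^KW$. A classical point $y$ of $S_\infty$ identifies the stalk $\bW_y$ with $W$. The Galois action on it is given by the homomorphism $\rho_y:\Gamma_L\to G(\Q_p)$ with $\sigma y=y\rho_y(\sigma)$.

\begin{thm}[{\cite[Theorem 1.2]{LZ}, \cite[Theorem 5.3.1]{DLLZ}}]\label{RH}
The local system $\bW$ is de Rham. Over $\Qpb\cong\mathbb C$, the filtered connection $D_\dR(\bW)$ is the analytification of the automorphic bundle $\cW$ attached to $W$, with its Hodge filtration and its flat connection. This is functorial in $W$, and compatible with tensor products, Hecke operators, and morphisms of Shimura data.
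\end{thm}

We write $c_y:W\otimes B_\dR\to\cW_y\otimes B_\dR$ for the comparison isomorphism at $y$. For $g\in G(\Q_p)$ we identify $\cW_{yg}$ with $\cW_y$ by the Hecke action. Then
\begin{equation}\label{hecke}
\rho_{yg}=g^{-1}\rho_yg,\qquad c_{yg}=c_y\circ g .
\end{equation}

The theorem has two consequences. First, the Hodge--Tate cocharacters of the $\rho_y$ form one minuscule conjugacy class $[\mu]$. It is the class of Hodge cocharacters or its inverse, according to the normalization of canonical models. Second, a horizontal trivialization of the bundles $\cW$ near a classical point defines a \emph{period map} to a flag variety of $G$, and this map is \'etale. Indeed, its differential is the Kodaira--Spencer map, which is bijective because $\cX$ is open in its compact dual.

\subsection{Group-theoretic data}
Fix a maximal torus $T\subset G_{\Q_p}$, a finite Galois extension $F/\Q_p$ splitting it, and $\mu\in X_*(T)\cap[\mu]$. We always take $L\supset F$. Let $W_F=\bigoplus W^i$ be the grading defined by $\mu$. In particular $\fg_F=\fg^{-1}\oplus\fg^0\oplus\fg^1$, where $\fg=\Lie G$.

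Let $M$ be the common centralizer of the cocharacters $\tau\mu$, for $\tau\in\Gal(F/\Q_p)$. Let $U$ be the unipotent group whose roots are the $\alpha$ for which the integers $\langle\alpha,\tau\mu\rangle$ are all nonnegative and not all zero. Both groups are defined over $\Q_p$. Put $Q=MU$ and $\fu=\Lie U$. The group $Q$ preserves each $\bigoplus_{j\ge i}W^j$, and we write $q\mapsto\bar q$ for the resulting projection to the centralizer of $\mu$. Define
\[
\delta=\prod_\tau\tau(\mu(p)),\qquad \eta(\sigma)=\prod_\tau\tau\bigl(\mu(\chi_F(\sigma))\bigr)\quad(\sigma\in I_F),
\]
where $\chi_F:I_F\to\cO_F^\times$ is the Lubin--Tate character. These elements are central in $M(\Q_p)$, and $\Ad(\delta^n)\to0$ on $\fu$ as $n\to\infty$. The homomorphism $\eta$ is crystalline with Hodge--Tate cocharacter $\mu$.

\begin{defn}
A $\Q_p$-subalgebra $\fa\subset\fu$ is \emph{admissible} if it is abelian and normalized by $Q$.
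\end{defn}

We fix an admissible $\fa$ and a lattice $\Lambda\subset\fa$, and put $\Lambda^\vee=\Hom(\Lambda,\Z_p)$. We have $\fa_F=\fa^0\oplus\fa^1$, and the Galois conjugates of $\fa^1$ span $\fa_F$.

By the \emph{ordinary case} we mean that $\mu$ is defined over $\Q_p$ and $\fa=\fu$. Then $Q$ is the parabolic subgroup attached to $\mu$, we have $\fu_F=\fg^1$, and $\eta$ is the composite of $\mu$ with the cyclotomic character.

\subsection{The Igusa tower}
Call a classical point \emph{good} if the stalk there of the $\ell$-adic local system attached to a faithful representation of $G$ is potentially unramified.

\begin{defn}
The \emph{Igusa tower} $\Ig$ is the set of good points $y\in S_\infty(\Qpb)$ such that, for $L$ large, $\rho_y(\Gamma_L)\subset Q(\Q_p)$ and the projection $\rho_y^M$ of $\rho_y$ to $M$ agrees with $\eta$ on $I_L$.
\end{defn}

By \eqref{hecke}, $\Ig$ is stable under $Q(\Q_p)$. The next proof adapts an argument of \cite{KMS}.

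\begin{prop}\label{nonempty}
The set $\Ig$ is nonempty.
\end{prop}

\begin{proof}
There is a maximal $\Q$-torus $T'\subset G$ with the following three properties. It is $G(\Q_p)$-conjugate to $T$. Some $x\in\cX$ factors through $T'_{\mathbb R}$. The image of $\Gal(\overline\Q/E)$ in $\operatorname{Aut}X_*(T')$ contains the Weyl group.

To find it, apply weak approximation to regular semisimple elements of $\fg$. For the third property, use auxiliary primes that split completely in an extension of $E$ splitting $G$. At these primes prescribe one unramified torus for each conjugacy class of the Weyl group. A subgroup meeting every conjugacy class is the whole group.

At the special point $[x,1]$, Galois acts through the reciprocity map of $(T',x)$. So this point is good, and its $p$-adic representation has values in $T'(\Q_p)$. On an open subgroup of inertia, that representation is the homomorphism $\eta$ attached to some $\mu'\in X_*(T')\cap[\mu]$. Conjugating the point by $\Gal(\overline\Q/E)$ conjugates $\mu'$. Hence every element of the Weyl orbit $X_*(T')\cap[\mu]$ occurs in this way. A $G(\Q_p)$-translate of a suitable conjugate therefore lies in $\Ig$.
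\end{proof}

In particular, at an ordinary prime there are points with ordinary Galois representation. Conversely, the filtration at such a point is defined over $\Q_p$, and any $\Q_p$-cocharacter splitting it lies in $[\mu]$. So $p$ is ordinary exactly when ordinary points exist.

The next statement is trivial when $S_K$ is proper. Related $\ell$-adic criteria appear in \cite{IM,BST}.

\begin{prop}\label{bounded}
The good points of $S_K$ lie in a finite union of affinoids.
\end{prop}

\begin{proof}
After passing to a finite \'etale cover, we may assume that the $\ell$-adic monodromy is trivial modulo $\ell^2$. Apply de Jong's theorem \cite[Theorem 6.5]{dJ} to any projective model of a compactification of a component. It gives a projective strictly semistable pair $(\mathcal Y,\mathcal Z)$ over some $\cO_L$, with $\mathcal Z$ containing the special fiber, and a proper surjection from $Y=\mathcal Y\smallsetminus\mathcal Z$ to the component. It suffices to bound the good points of $Y$.

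Near a closed point of the special fiber, $\mathcal Z$ is defined by $z_1\cdots z_aw_1\cdots w_c$. Here the $z_i$ define the horizontal components, and $w_1\cdots w_c$ is a unit times a uniformizer. By Abhyankar's lemma the local monodromy factors through $\Z_\ell(1)^{a+c}$. Let $N_i$ and $N'_j$ be the logarithms of its generators. Up to simultaneous conjugation and scaling, they depend only on the connected stratum containing the point \cite[1.7.8]{De}. There are finitely many such strata.

We claim that $\sum n_iN_i\ne0$ if the integers $n_i\ge0$ are not all zero. The locus $z_1=\dots=z_a=0$ is flat over $\cO_L$, so the $N_i$ are also the local monodromies at a complex boundary point. Near that point, take a punctured disc in $Y(\mathbb C)$ on which $z_i$ has order $n_i$. If $\sum n_iN_i=0$, the monodromy of this disc in the arithmetic group is trivial, so the disc lifts to a component of $\cX$. That component is a bounded convex domain, so the lift extends across the puncture with values in the domain. This contradicts the properness of $Y\to S_K$.

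By the claim, there is a $\Q$-linear form $\lambda$ on the $\Q$-span of the $N_i$ and $N'_j$ with $\lambda(N_i)\ge1$ for all $i$. Let $b\in Y(\Qpb)$ specialize to our closed point. Normalize the valuation so that $\sum_j\operatorname{val}w_j(b)=1$. Inertia at $b$ acts through the one-parameter group generated by
\[
\sum_i\operatorname{val}z_i(b)\,N_i+\sum_j\operatorname{val}w_j(b)\,N'_j .
\]
If $b$ is good, this vanishes. Applying $\lambda$ gives $\sum_i\operatorname{val}z_i(b)\le\max_j|\lambda(N'_j)|_\infty$. So the good points stay a fixed distance from the horizontal boundary.
\end{proof}

\section{Differential operators}\label{diffops}

\subsection{Maass--Shimura operators}
Put $\Fil^j_\mu W=\bigoplus_{i\le-j}W^i$. A \emph{frame} at a point $b$ is a tensor isomorphism $\omega$ from the functor $W\mapsto W$ to the functor $W\mapsto\cW_b$ that carries $\Fil_\mu$ to the Hodge filtration. Frames form a torsor $\cP_K\to S_K$ under the parabolic subgroup with Lie algebra $\fg^{-1}\oplus\fg^0$.

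A \emph{nearly holomorphic form} of level $K$ is a regular function on $\cP_{K,C}$. It is \emph{holomorphic} if it is invariant under $\exp\fg^{-1}$. Thus the holomorphic forms are the coordinates of sections of automorphic vector bundles of all weights. We impose no condition at the cusps.

Since period maps are \'etale, parallel transport identifies $\cP_K$ locally with an open subset of the $G$-torsor of all tensor isomorphisms onto a fixed fiber. For $X\in\fg_C$, the flow $\omega\mapsto\omega\exp(sX)$ therefore defines a vector field $\nabla_X$ on $\cP_K$. It is algebraic and Hecke equivariant. The fields $\nabla_X$ with $X\in\fg^1$ commute, so every $P\in\Sym\fg_C^1$ defines an operator $P(\nabla)$. These are the algebraic Maass--Shimura operators, as in \cite{GvHH}. The $C^\infty$ operators are obtained by evaluating $P(\nabla)f$ on frames that carry the grading by $\mu$ to the Hodge decomposition.

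\subsection{Canonical frames}
The following lemma replaces the Igusa trivialization and Dwork's unit root splitting.

\begin{lem}\label{frame}
For $y\in\Ig$, the map $c_y\circ\mu(t)^{-1}$ sends $W\otimes B_\dR^+$ onto $\cW_y\otimes B_\dR^+$. Its reduction modulo $t$ is a frame $\omega(y)$ defined over $C$. For $q\in Q(\Q_p)$ we have $\omega(yq)=\omega(y)\bar q$.
\end{lem}

\begin{proof}
The lattice $\Xi=\bigoplus_iW^i\otimes_Ft^{-i}B_\dR^+$ is Galois stable, because $\rho_y$ preserves each $\bigoplus_{j\ge i}W^j$. The group $U$ acts unipotently, and $\eta$ has Hodge--Tate cocharacter $\mu$. Hence $\Xi/t\Xi$, as a semilinear representation of $I_L$, is a successive extension of copies of $C$. The same is true of $\Xi_0=c_y^{-1}(\cW_y\otimes B_\dR^+)$.

Let $a$ be maximal with $\Xi\subset t^a\Xi_0$. Then there is a nonzero equivariant map $\Xi/t\Xi\to(\Xi_0/t\Xi_0)(a)$, so $a=0$ by Tate's theorem. By symmetry $\Xi=\Xi_0$.

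The $j$-th step of the Hodge filtration on $\Xi_0/t\Xi_0$ is the image of $\Xi_0\cap t^j(W\otimes B_\dR^+)$, which corresponds to $\bigoplus_{i\le-j}W^i$. The last assertion follows from \eqref{hecke} and $\mu(t)q\mu(t)^{-1}\equiv\bar q\bmod t$.
\end{proof}

\begin{lem}\label{framebound}
Let $Y\subset S_K$ be an affinoid on which $\cW$ has a basis. The matrices of $\omega(y)$ and $\omega(y)^{-1}$ are bounded as $y$ ranges over the points of $\Ig$ above $Y$.
\end{lem}

\begin{proof}
By \cite[Section 7]{Sc}, $\mathbb M_0=(\cW\otimes\cO\mathbb B_\dR^+)^{\nabla=0}$ is a locally free $\mathbb B_\dR^+$-lattice in $\bW\otimes\mathbb B_\dR$, with reduction $\cW\otimes\widehat\cO$. Its fiber at a classical point $y$ is $\cW_y\otimes B_\dR^+$. Choose finitely many affinoid perfectoids $\operatorname{Spa}(R,R^+)$ over $C$ that form a pro-\'etale cover of the preimage of $Y$ in $S_\infty$, and on which the given basis lifts to a basis of $\mathbb M_0$.

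Let $w\in W^i$. For some $N$, its coordinates in these bases lie in $p^{-N}t^{-N}\mathbb A_{\inf}(R^+)$ modulo $t^{i+1}$. Their values at all $C$-points are therefore bounded in the Banach space $t^{-N}B_\dR^+/t^{i+1}B_\dR^+$. At a point $y\in\Ig$ these values lie in the closed subspace $t^iC$, and they are $t^i$ times the coordinates of $\omega(y)w$. So the latter are bounded. For the inverse, apply this to the dual of $W$.
\end{proof}

\begin{lem}\label{CM}
If $y\in\Ig$ is special, then $\omega(y)$ carries the grading by $\mu$ to the Hodge decomposition. Thus the derivatives $P(\nabla)f$ evaluated at $\omega(y)$ are the $C^\infty$ Maass--Shimura derivatives at $y$, written in the basis $\omega(y)$.
\end{lem}

\begin{proof}
Let $T'$ be a $\Q$-torus defining $y$. By Theorem \ref{RH}, each $\gamma\in T'(\Q)$ acts on $\cW_y$, and on $\bW_y=W$ by some $\gamma_p\in G(\Q_p)$, compatibly with $c_y$. By Lemma \ref{frame}, $\mu(t)\gamma_p\mu(t)^{-1}$ is integral. Its reduction modulo $t$ consists of the diagonal blocks of $\gamma_p$, so it commutes with $\mu$. The grading defined by $\omega(y)$ is therefore stable under $T'$. The Hodge cocharacter factors through $T'$, so the only $T'$-stable splitting of the Hodge filtration is the Hodge decomposition.
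\end{proof}

\subsection{$p$-adic automorphic forms}
We regard a nearly holomorphic form $f$ as the function $y\mapsto f(\omega(y))$ on $\Ig$. It is bounded, by Proposition \ref{bounded} and Lemma \ref{framebound} for a faithful $W$. We write $\|f\|$ for its supremum norm.

The group $Q(\Q_p)$ acts isometrically on bounded functions by $(qf)(y)=f(yq)$. On forms, this is the Hecke action of $q$ combined with the action of $\bar q$ on the torsor. In particular,
\begin{equation}\label{equiv}
q\circ P(\nabla)\circ q^{-1}=(\Ad(\bar q)P)(\nabla).
\end{equation}

\begin{defn}
A form is \emph{adapted} if its level contains $\exp\Lambda$ and it is invariant under the action of $\exp\fa^0$ on the torsor. The space $V$ of \emph{$p$-adic automorphic forms} is the closure of the adapted holomorphic forms in the bounded functions on $\Ig$. The closure of all adapted forms is denoted $V^\nh$.
\end{defn}

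The group $\fa/\Lambda$ acts on $V$ and on $V^\nh$ through the Hecke operators $\exp a$.

\begin{rmk}
In the setting of \cite{EFMV}, a point of $\Ig/\exp\Lambda$ is an abelian variety with good ordinary reduction, together with an Igusa structure and a trivialization of the similitude. The frame $\omega(y)$ is given by the Igusa structure and the unit root splitting. Thus $\|\cdot\|$ is the usual $p$-adic norm and $P(\nabla)$ is the usual $p$-adic differential operator. By the density theorem \cite[Theorem 8.3]{Hi}, $V$ is Hida's space over $C$, with all components included.
\end{rmk}

\section{Localization at a point of the Igusa tower}\label{local}

\subsection{Local systems with constant isocrystal}
Let $Y$ be a smooth geometrically connected affinoid over $L$. We consider $\Q_p$-local systems on $Y$ that admit a lattice.

\begin{defn}
A de Rham local system $\bL$ on $Y$ has \emph{constant isocrystal} if there are a $\varphi$-module $D$ and a horizontal isomorphism $D\otimes\cO_Y\cong D_\dR(\bL)$ with the following property. At each classical point $b$ the stalk $\bL_b$ is crystalline, and the fiber of this isomorphism comes from an isomorphism of $\varphi$-modules between $D_\cris(\bL_b)$ and the scalar extension of $D$.
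\end{defn}

This property is preserved by pullbacks, duals, and tensor products.

\begin{thm}[Shimizu]\label{shimizu}
Let $\bL$ be a de Rham local system on a smooth rigid variety over $L$, and let $b$ be an $L$-point with $\bL_b$ crystalline. After a finite extension of $L$, the local system has constant isocrystal on a polydisc around $b$.
\end{thm}

More precisely, Shimizu proves that $\bL$ becomes horizontal semistable near $b$ after a finite extension \cite[Theorems 1.1 and 1.9, arXiv numbering]{Sh}. That is, it is associated, over his horizontal period ring $B_{\mathrm{st}}^\nabla$, with a single $(\varphi,N)$-module $D$. Specializing this comparison at classical points identifies $D$ with the modules $D_{\mathrm{st}}$ of all the stalks. The stalk at $b$ shows that $N=0$, which gives the statement above.

\begin{lem}\label{rigidity}
Let $\bL$ and $\bL'$ have constant isocrystal on $Y$. Let $b\in Y(L)$, and let $\alpha:\bL_b\to\bL'_b$ be a Galois equivariant map. If the horizontal extension of $D_\dR(\alpha)$ preserves the filtrations, then it is induced by a morphism $\bL\to\bL'$ extending $\alpha$.
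\end{lem}

\begin{proof}
Put $\mathbb E=\mathcal Hom(\bL,\bL')$. The horizontal extension $s$ is a horizontal section of $\Fil^0D_\dR(\mathbb E)$, and hence a section of $\mathbb E\otimes\mathbb B_\dR^+$. Let $\bar s$ be its image in $\mathbb E\otimes\widehat\cO$.

The value of $s$ at $b$ shows that $s$ is a $\varphi$-invariant element of the constant isocrystal of $\mathbb E$. So at every classical point $b'$, its value lies in $D_\cris(\mathbb E_{b'})^{\varphi=1}\cap\Fil^0$. This is the space of Galois invariants of $\mathbb E_{b'}$.

Trivialize $\mathbb E$ on affinoid perfectoids that are pro-\'etale over $Y$. The coordinates of $\bar s$ are then functions taking values in $\Q_p$ at all points above classical points. These points are dense, and $\Q_p$ is closed in the adic affine line. So the coordinates take values in $\Q_p$ everywhere. Since a perfectoid ring is uniform, they are sections of the sheaf of continuous $\Q_p$-valued functions. Thus $\bar s$ is a section of $\mathbb E$, with stalk $\alpha$ at $b$. Its image in $D_\dR(\mathbb E)$ is horizontal and agrees with $s$ at $b$, so it equals $s$.
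\end{proof}

\subsection{A formal group and its Kummer local system}\label{kummer}
By \cite[Theorem B]{SW}, $p$-divisible groups over $\cO_C$ are equivalent to pairs consisting of a $\Z_p$-lattice and a subspace of its scalar extension to $C$. Let $H$ correspond to $(\Lambda,\fa_C^1)$. Thus $T_pH=\Lambda$ and $\Lie H\otimes C=\fa^1_C$.

Each $\xi\in\Lambda^\vee$ defines a homomorphism $\chi_\xi:H\to\mu_{p^\infty}$ with derivative $\xi|_{\fa^1}$. No nonzero $\xi$ vanishes on $\fa^1$, so $H$ is connected. We regard it as a formal group, so that $\cO(H)$ is a power series ring over $\cO_C$. In the ordinary case $H=\Lambda\otimes\widehat{\mathbb G}_m$.

The generic fiber $\bH$ of $H$ is an open unit polydisc, with logarithm $\log:\bH\to\fa^1_C$. Let $\bH_s$ be the closed subdisc of radius $s\in p^\Q$, $s<1$. The tower $\tH=\varprojlim_p\bH$ is a $\Lambda$-torsor over $\bH$. We write $\tilde h\mapsto h$ for the projection and $\tH_s$ for the preimage of $\bH_s$. The preimage of the torsion subgroup is $V_pH=\fa$.

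Define a section $\Log$ of $\fa\otimes\mathbb B_\dR$ on $\tH$ by
\[
\xi(\Log\tilde h)=t^{-1}\log[\chi_\xi(\tilde h)]\qquad(\xi\in\Lambda^\vee).
\]
The brackets denote the Teichm\"uller lift of a compatible system of $p$-power roots. The map $\Log$ is additive and is the identity on $\fa$. Its values at $C$-points lie in $\fa\otimes B_\cris^{\varphi=1}$, and
\begin{equation}\label{polar}
t\Log\tilde h\equiv\log h\bmod t .
\end{equation}

Now let $y\in\Ig$, and suppose that $\rho_y$ is crystalline on $\Gamma_L$ and normalizes $\Lambda$. Then $\fa$ is crystalline with Hodge--Tate weights in $\{0,1\}$, and its weight one subspace is $\fa^1_C$. By \cite[Corollary 2.2.6]{Ki} it is the rational Tate module of a $p$-divisible group over $\cO_L$. After an isogeny we obtain a group $H_y$ with Tate module $\Lambda$, which is a model of $H$. We use it to define $\bH$ over $L$, and to speak of classical points of $\bH$ and $\tH$. The section $\Log$ is Galois equivariant, because the factor $t^{-1}$ cancels the Tate twist in Cartier duality.

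Let $\bW'$ be the local system on $\bH$ over $L$ whose stalks consist of the classes $[\tilde h,w]$, $w\in W$, where
\[
[\tilde h+\lambda,w]=[\tilde h,\exp(\lambda)w]\quad(\lambda\in\Lambda),\qquad
\sigma[\tilde h,w]=[\sigma\tilde h,\rho_y(\sigma)w]\quad(\sigma\in\Gamma_L).
\]

\begin{lem}\label{model}
The local system $\bW'$ has constant isocrystal on each $\bH_s$. We have $D_\dR(\bW')=\cW_y\otimes\cO$ with the trivial connection, and the filtration at $h$ is the image of $\Fil_\mu$ under
\[
\omega_y(h):=\omega(y)\exp(\log h).
\]
At a classical point $\tilde h$, the comparison isomorphism is $c'=c_y\exp(\Log\tilde h)$. The map $c'\mu(t)^{-1}$ is an isomorphism of $B^+_\dR$-lattices, and its reduction lies in $\omega_y(h)\exp\fa_C^0$.
\end{lem}

\begin{proof}
The formula $[\tilde h,w]\mapsto c_y\exp(\Log\tilde h)w$ is well defined and Galois equivariant. So it gives an isomorphism $\bW'\otimes\mathbb B_\dR\cong\cW_y\otimes\mathbb B_\dR$. Tensoring with $\cO\mathbb B_\dR$ shows that $\bW'$ is de Rham, with the stated connection and comparison maps. The isocrystal is constant because $\exp(\Log\tilde h)\in G(B_\cris^{\varphi=1})$.

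Finally,
\[
c'\mu(t)^{-1}=c_y\mu(t)^{-1}\exp\bigl(\Ad(\mu(t))\Log\tilde h\bigr).
\]
By \eqref{polar}, $\Ad(\mu(t))\Log\tilde h$ is integral, and its reduction lies in $\log h+\fa^0_C$. This proves the last assertion. The filtration at classical points, and hence everywhere, is read off from it as in Lemma \ref{frame}.
\end{proof}

\subsection{Analytic continuation}

\begin{thm}\label{disc}
Let $y\in\Ig$. Then $\rho_y$ is crystalline for $L$ large, and there is a map of towers $\iota:\tH\to S_\infty$ with the following properties.
\begin{enumerate}
\item For $\lambda\in\Lambda$ we have $\iota(\tilde h+\lambda)=\iota(\tilde h)\exp\lambda$. Thus $\iota$ induces an analytic map $\bH\to S_{K,C}$ whenever $K\supset\exp\Lambda$.
\item For $a\in\fa$ we have $\iota(a)=y\exp a$.
\item The pullback of $\cW$ to $\bH$ is $\cW_y\otimes\cO$ with the trivial connection, and $\omega_y$ is an analytic lift $\bH\to\cP_{K,C}$.
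\item If $\tilde h$ is classical, then $\iota(\tilde h)\in\Ig$, and
\[
\rho_{\iota(\tilde h)}(\sigma)=\exp(\sigma\tilde h-\tilde h)\rho_y(\sigma),\qquad
\omega(\iota(\tilde h))\in\omega_y(h)\exp\fa^0_C .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Fix a level $K$ and a faithful representation $W$. Put $y_n=y\delta^{-n}\in\Ig$.

\emph{Step 1: a limit point.}
Conjugation by $\delta$ is trivial on $M$ and contracts $U$. So we can choose $L$ such that $\rho_y(\Gamma_L)$ normalizes $\Lambda$ and $\delta^n\rho_y(\Gamma_L)\delta^{-n}\subset K$ for all $n\ge0$. By \eqref{hecke}, the images of all the $y_n$ in $S_K$ are then $L$-rational. By Proposition \ref{bounded} they lie in a compact subset of $S_K(L)$.

At each finite level, the points above $S_K(L)$ are defined over one finite extension of $L$. Hence a subsequence of $(y_n)$ converges, at every level, to a point $z\in S_\infty(\Qpb)$. From now on $n$ runs through this subsequence. Passing to the limit in $\sigma y_n=y_n\delta^n\rho_y(\sigma)\delta^{-n}$ gives $\rho_z=\rho_y^M$. This agrees with $\eta$ on inertia, so it is crystalline.

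\emph{Step 2: a neighborhood of the limit.}
Enlarge $L$, and choose a closed polydisc $\bB\subset S_K$ around the image of $z$ on which $\bW$ has constant isocrystal (Theorem \ref{shimizu}). Shrink it so that the period map $\pi$, with values in filtrations of $\cW_z$, is an open immersion on $\bB$.

We may also assume that a lattice in the $\ell$-adic local system is constant modulo $\ell$ on $\bB$. Its geometric monodromy on $\bB$ is then pro-$\ell$. A closed polydisc over $C$ has no nontrivial $\Z/\ell$-coverings, so this monodromy is trivial. Since $\bB$ contains the images of the good points $y_n$ for large $n$, all its classical points are good.

For such $n$, $\rho_{y_n}$ is crystalline. So $\rho_y$ is crystalline too, and Section \ref{kummer} applies.

\emph{Step 3: mapping $\bH_s$ into $\bB$.}
Let $\tau_n:\cW_y=\cW_{y_n}\to\cW_z$ be parallel transport in $\bB$, and put $g_n=\tau_n\omega(y_n)=\tau_n\omega(y)\delta^{-n}$. By Lemma \ref{framebound}, $g_n$ and $g_n^{-1}$ are bounded. Applying $\tau_n$ to the filtration of $D_\dR(\bW')$ gives an $L$-analytic map from $\bH$ to the flag variety. By Lemma \ref{model} it is
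\begin{equation}\label{period}
h\longmapsto\tau_n\omega(y)\exp(\log h)\Fil_\mu=\exp\bigl(g_n(\Ad(\delta^n)\log h)g_n^{-1}\bigr)\,\pi(y_n).
\end{equation}
Fix $s<1$. The exponential on the right tends to $1$ uniformly on $\bH_s$, and $\pi(y_n)\to\pi(z)$. So for $n$ large, \eqref{period} maps $\bH_s$ into $\pi(\bB)$. Fix such an $n$, large enough that also $\delta^n\exp(\Lambda)\delta^{-n}\subset K$. Composing \eqref{period} with $\pi^{-1}$ gives a map $j:\bH_s\to\bB$ that sends $0$ to the image of $y_n$.

\emph{Step 4: lifting to the tower.}
The map $\delta^n:\bW'_0=W\to W=\bW_{y_n}$ is Galois equivariant. By \eqref{hecke} it induces the identification $\cW_y=\cW_{y_n}$. Its horizontal extension $D_\dR(\bW')\to j^*\cW$ preserves the filtrations, by the definition of $j$. So by Lemma \ref{rigidity} it extends to an isomorphism $\beta:\bW'\to j^*\bW$.

Since $W$ is faithful, $\beta$ determines the monodromy of the pointed $K$-torsor $j^*S_\infty$: it is the conjugate by $\delta^n$ of the monodromy of $\bW'$. Hence $j$ lifts to a map $\tilde\jmath:\tH_s\to S_\infty$ with $\tilde\jmath(0)=y_n$ and $\beta[\tilde h,w]=[\tilde\jmath(\tilde h),\delta^nw]$. Put $\iota(\tilde h)=\tilde\jmath(\tilde h)\delta^n$. Then $\iota(0)=y$, and
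\[
\iota(\tilde h+\lambda)=\iota(\tilde h)\exp\lambda,\qquad\sigma(\iota(\tilde h))=\iota(\sigma\tilde h)\rho_y(\sigma).
\]
This gives (1) and the formula for $\rho_{\iota(\tilde h)}$ on $\tH_s$. That formula, together with Step 2, shows that $\iota(\tilde h)\in\Ig$ for classical $\tilde h$.

The isomorphism $D_\dR(\beta)$ identifies $\iota^*\cW$ with $\cW_y\otimes\cO$ in such a way that
\begin{equation}\label{cformula}
c_{\iota(\tilde h)}=c_y\exp(\Log\tilde h).
\end{equation}
So (3) and the rest of (4) follow from Lemma \ref{model}. The maps $\omega_y(h)$ respect the tensors defining $G$ because those tensors are horizontal.

\emph{Step 5: torsion points and gluing.}
Let $a\in\fa\cap\tH_s$. Its logarithm is zero, so $a$ and $0$ have the same image in $\bB$. Thus $\iota(a)=yg$ for some $g\in G(\Q_p)$. The trivialization of $\iota^*\cW$ is pulled back from $\bB$, so at $a$ it is the Hecke identification $\cW_{yg}=\cW_y$. Comparing \eqref{cformula} with \eqref{hecke} gives $g=\exp(\Log a)=\exp a$. This proves (2).

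Finally, compare the maps constructed for two radii, at any level containing $\exp\Lambda$. Both send $0$ to $y$. By (3), their composites with the period map at $y$ agree near $0$. The period map is \'etale, so they agree near $0$, and hence on the smaller disc. Their equivariant lifts agree at $0$, so they too coincide. The maps therefore glue to $\tH$.
\end{proof}

\subsection{Serre--Tate expansions}
We give $\cO(H)[1/p]$ the Gauss norm, which is also the supremum norm on $\bH$.

\begin{cor}\label{expansion}
For $y\in\Ig$ and $f\in V^\nh$, there is a unique $f_y\in\cO(H)[1/p]$ such that $f_y(a)=f(y\exp a)$ for all torsion points $a\in\fa/\Lambda$. We have $\|f_y\|\le\|f\|$, and $f_y(h)=f(\iota(\tilde h))$ for all classical $\tilde h$. If $f$ is an adapted form and $X\in\fa^1_C$, then $(\nabla_Xf)_y=Xf_y$, where $X$ acts as an invariant derivation of $H$.
\end{cor}

\begin{proof}
Uniqueness holds because $\cO(H)=\varprojlim\cO(H[p^n])$ and each $H[p^n]$ is flat with reduced generic fiber.

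For an adapted form $f$, put $f_y=f\circ\omega_y$. This is analytic on $\bH$. By Theorem \ref{disc}(4) and the invariance of $f$ under $\exp\fa^0$, its value at a classical point is $f(\iota(\tilde h))$. Classical points are dense in $\bH(C)$, so $f_y$ is bounded by $\|f\|$ on the open unit polydisc. Its coefficients are therefore bounded by $\|f\|$. Its values at torsion points are given by Theorem \ref{disc}(2). The general case follows by continuity.

Since $\fa$ is abelian, $\nabla_Xf$ is adapted, and the map $h\mapsto\omega(y)\exp(\log h)$ carries the vector field $X$ to $\nabla_X$. This gives the last assertion.
\end{proof}

In the ordinary case, Theorem \ref{disc}(3) shows that $\bH\to S_K$ is \'etale. The next result shows that its image contains a canonical lift; for large $p$ compare \cite{BST}. By Lemma \ref{CM}, it implies that our operators are determined by the $C^\infty$ operators.

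\begin{prop}
In the ordinary case, an element of $V^\nh$ that vanishes at all special points of $\Ig$ is zero.
\end{prop}

\begin{proof}
We first show that $y\in\Ig$ is special if $\rho_y$ has values in $M$. Use the notation of Steps 1 and 2. The representations $\rho_{y_n}$ all equal $\rho_y$, and each $W^i$ is an unramified twist of a sum of copies of the $i$-th power of the cyclotomic character. So the Hodge filtration at $y_n$ is determined by the slope decomposition of the isocrystal, which is constant on $\bB$. Thus $\pi(y_n)$ is eventually constant.

It follows that $y_nk=y_{n'}$ for some $n<n'$ and $k\in K$. The element $k$ commutes with $\rho_y$, so it lies in $M$. Hence $g=\delta^{n'-n}k$ fixes $y$, and its eigenvalues on $\fg^{\pm1}$ are not units.

Write $y=[x,g_f]$ in the complex uniformization. The equation $yg=y$ gives $\gamma\in G(\Q)$ fixing $x$. The Hecke action of $g$ on $\cW_y$ is the action of $\gamma$, and by Lemma \ref{frame} it is also $\omega(y)g\omega(y)^{-1}$. So $\gamma$ has no nonzero fixed vector in the components of $\fg$ of Hodge types $(-1,1)$ and $(1,-1)$. Therefore $x$ is central in the connected centralizer of $\gamma$, and $y$ is special.

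For general $y$, write $\rho_y=\exp(c)\rho_y^M$, with $c$ a cocycle with values in $\fu$. Its class is crystalline, since up to sign it is the class of the subrepresentation $\fu\oplus\Q_p\,d\mu$ of $\fg$. By \cite[Example 3.10.1]{BK} it comes from $H_y(\cO_L)\otimes\Q$. That is, $c(\sigma)=\tilde h-\sigma\tilde h$ for a classical $\tilde h$. By Theorem \ref{disc}(4), for each $a\in\fu$ the representation at $\iota(\tilde h+a)\exp(-a)$ has values in $M$. So all the points $\iota(\tilde h+a)$ are special. If $f$ vanishes at them, then $f_y$ vanishes on a coset of the torsion subgroup. Hence $f_y=0$, and $f(y)=0$.
\end{proof}

\section{Main results on $p$-adic differential operators}\label{main}

\subsection{The action of the dual algebra}
Let $\cA^+$ be the continuous $\cO_C$-dual of $\cO(H)$. In coordinates, it consists of the functionals whose values on the monomials tend to $0$. Equivalently, it is the $p$-adic completion of $\bigcup_n\cO(H[p^n])^\vee$. Under convolution, $\cA=\cA^+[1/p]$ is a commutative Banach algebra.

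For $a\in\fa/\Lambda$, let $[a]\in\cA$ be evaluation at $a$. Since $H[p^n]_C$ is constant, these functionals span a \emph{dense} subalgebra $C[\fa/\Lambda]$ of $\cA$. The algebra $\cA$ also contains $\Sym\fa^1_C$, as the invariant differential operators evaluated at the origin.

\begin{thm}\label{action}
The Hecke action of $C[\fa/\Lambda]$ on $V^\nh$ extends uniquely to a continuous action of $\cA$. This action preserves $V$, and
\[
(\psi f)(y)=\psi(f_y),\qquad\|\psi f\|\le\|\psi\|\,\|f\|\qquad(\psi\in\cA).
\]
An element $P\in\Sym\fa_C^1$ acts on adapted forms by $P(\nabla)$. If $q\in Q(\Q_p)$ normalizes $\Lambda$, then $q\circ\psi\circ q^{-1}=\Ad(q)\psi$.
\end{thm}

\begin{proof}
For a finite sum $\psi=\sum b_a[a]$, Corollary \ref{expansion} gives
\[
(\psi f)(y)=\sum b_af(y\exp a)=\psi(f_y).
\]
This has absolute value at most $\|\psi\|\,\|f\|$. So the action extends by density, and both formulas persist. The stability of $V$ and the equivariance hold for the elements $[a]$, and hence for all of $\cA$. For an adapted form $f$, the value of the functional $P$ on $f_y$ is $(P(\nabla)f)_y(0)=(P(\nabla)f)(y)$.
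\end{proof}

In particular, these derivatives of a holomorphic form are uniform limits of holomorphic forms.

For $\psi\in\cA$, put $\hat\psi(\xi)=\psi(\chi_\xi)$. This Fourier transform is a homomorphism $\cA\to\Cont(\Lambda^\vee,C)$. It sends $X\in\fa^1_C$ to the function $\xi\mapsto\xi(X)$, and we use it to regard $\Sym\fa_C^1$ as an algebra of functions on $\Lambda^\vee$. It identifies $C[\fa/\Lambda]$ with the locally constant functions. For $\Omega\subset\Lambda^\vee$ compact open, let $e_\Omega\in C[\fa/\Lambda]$ be the idempotent corresponding to its characteristic function.

Let $J\subset Q(\Q_p)$ be a compact group of unipotent elements with $J\cap\exp\fa=\exp\Lambda$. The choice $J=\exp\Lambda$ is allowed, and gives $V^J=V$.

\begin{lem}\label{nonzero}
If $\Omega$ is nonempty and $J$-stable, then $e_\Omega V^J\ne0$.
\end{lem}

\begin{proof}
Write $e_\Omega=\sum b_a[a]$, with $a\in p^{-n}\Lambda/\Lambda$. The coefficient $b_0$ is the volume of $\Omega$, so it is nonzero. Fix $y\in\Ig$, using Proposition \ref{nonempty}. The compact group $J\exp(p^{-n}\Lambda)$ acts freely on $S_\infty$. Hence there is a level $K\supset J$ such that $y\exp a\ne y$ in $S_K$ for every nonzero $a$ in the sum.

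The canonical bundle of $S_K$ is automorphic, and it is ample by the theorem of Baily and Borel. So some power of it has a section $f$ that vanishes at these finitely many points but not at $y$. As a function on $\cP_K$, $f$ transforms by a character, which is trivial on unipotent elements. Thus $f\in V^J$, and $(e_\Omega f)(y)=b_0f(y)\ne0$.
\end{proof}

\subsection{Ordinary primes}

\begin{thm}\label{ordinary}
In the ordinary case, there is a unique continuous action of $\Cont(\Lambda^\vee,C)$ on $V$ in which each polynomial $P$ acts on adapted holomorphic forms by $P(\nabla)$. Locally constant functions act by Hecke operators. If $\phi$ is $J$-invariant, then it preserves $V^J$, and its norm as an operator on $V^J$ is $\sup|\phi|$.
\end{thm}

\begin{proof}
A basis of $\Lambda$ gives coordinates $q_1,\dots,q_d$ on $H=\Lambda\otimes\widehat{\mathbb G}_m$ in which $\chi_\xi=\prod q_i^{\xi_i}$. The functional extracting the coefficient of $\prod(q_i-1)^{n_i}$ has Fourier transform $\prod\binom{\xi_i}{n_i}$. By Mahler's theorem, the Fourier transform is therefore an isometric isomorphism $\cA\cong\Cont(\Lambda^\vee,C)$, and polynomials are dense. Everything except the lower bound for the norm now follows from Theorem \ref{action}.

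Suppose $\phi\ne0$, and let $c$ be a value of $\phi$ of maximal absolute value. The set $\Omega=\{\xi:|\phi(\xi)-c|\le|pc|\}$ is nonempty, compact, open, and $J$-stable. By Lemma \ref{nonzero} there is a nonzero $f\in V^J$ with $e_\Omega f=f$. Then $\|\phi f-cf\|\le|pc|\,\|f\|$, so $\|\phi f\|=|c|\,\|f\|$.
\end{proof}

Concretely, $f_y=\int q^\xi\,d\nu(\xi)$ for a bounded measure $\nu$ on $\Lambda^\vee$, and $(\phi f)_y=\int\phi(\xi)q^\xi\,d\nu(\xi)$. This is clear for $\phi=\widehat{[a]}$, and follows in general by density.

\section{$p$-adic families of automorphic forms}\label{fam}

\subsection{Symmetric weights}
Assume from now on that $G$ is quasi-split at $p$. Take $T$ in a Borel subgroup $TN$ defined over $\Q_p$, and take $\mu$ dominant. Then $Q$ is a parabolic subgroup containing $TN$, and $\Ig$ is the $\mu$-ordinary tower.

Let $T_0$ be the maximal compact subgroup of $T(\Q_p)$, and let $J\subset N(\Q_p)$ be a compact open subgroup normalized by $T_0$. A $J$-invariant function on $\Ig$ has \emph{weight} $w$ if $T_0$ acts on it by the character $w$.

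Let $N_\mu$ be the centralizer of $\mu$ in $N_F$. By the theorem of Hua, Kostant, and Schmid (see \cite{Jo}),
\[
(\Sym\fg^1)^{N_\mu}=F[m_1,\dots,m_r],
\]
where $r$ is the rank of the symmetric domain. Each $m_i$ belongs to one simple factor of $\fg_F$ and has a weight $\lambda_i\in X^*(T)$. In a given factor, the generator of degree $j$ has weight $\gamma_1+\dots+\gamma_j$. Here $\gamma_1,\gamma_2,\dots$ are Harish-Chandra's strongly orthogonal roots, beginning with the highest root.

A \emph{symmetric weight} is a character $\kappa=\prod\lambda_i^{k_i}$ with all $k_i\ge0$. We put
\[
\phi_\kappa=\prod m_i^{k_i},\qquad\Theta^\kappa=\phi_\kappa(\nabla).
\]
By \eqref{equiv}, $\Theta^\kappa$ sends weight $w$ to weight $w\kappa$. A \emph{$p$-adic symmetric weight} is a tuple $\chi=(\chi_i)$ of continuous characters $\cO_F^\times\to C^\times$. We regard it as the function $\prod\chi_i(x_i)$ on $\cO_F^r$, extended by zero, and we put $\kappa_\chi=\prod\chi_i\circ\lambda_i$.

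\subsection{Ordinary primes}
Suppose that $p$ is ordinary. Take $\fa=\fu$ and $\Lambda=\log(J\cap U(\Q_p))$. Scale each $m_i$ so that its maximum absolute value on $\Lambda^\vee$ is $1$.

\begin{cor}\label{families}
The operators $\Theta^\kappa$ extend to $V^J$, and there
\[
\|\Theta^\kappa-\Theta^{\kappa'}\|=\sup_{\xi\in\Lambda^\vee}|\phi_\kappa(\xi)-\phi_{\kappa'}(\xi)|.
\]
For each $f\in V^J$ there is a unique $V^J$-valued measure $\nu_f$ on $\cO_F^r$ with $\int\prod x_i^{k_i}\,d\nu_f=\Theta^\kappa f$ and $\nu_f(Z)=e_{m^{-1}(Z)}f$ for compact open $Z$, where $m=(m_1,\dots,m_r)$. It is bounded by $\|f\|$. The operator $\Theta^\chi f=\int\chi\,d\nu_f$ sends weight $w$ to weight $w\kappa_\chi$, and $\chi\equiv\chi'\bmod p^e$ implies $\Theta^\chi\equiv\Theta^{\chi'}\bmod p^e$.
\end{cor}

\begin{proof}
For a continuous function $g$ on $\cO_F^r$, the function $g\circ m$ on $\Lambda^\vee$ is $J$-invariant. Put $\int g\,d\nu_f=(g\circ m)f$ and apply Theorem \ref{ordinary}. An element $b\in T_0$ multiplies $\chi\circ m$ by $\kappa_\chi(b)$, so the assertion on weights follows from Theorem \ref{action}.
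\end{proof}

Now consider a unitary group of signature $(a_\tau,b_\tau)_\tau$, at a prime $p$ that splits completely in the CM field. Take $J=N(\Z_p)$. Then $\Lambda^\vee=\prod_\tau M_{a_\tau\times b_\tau}(\Z_p)$, and in suitable bases the $m_i$ are the leading principal minors. The exponents $k_i$ are the successive differences of the parts of $\kappa$. Our $\Theta^\kappa$ is that of \cite{EFMV}, except that there the minor of size $j$ is multiplied by $j!$, which is a unit when $p>n$.

\begin{cor}\label{unitary}
In this situation, let $p$ be arbitrary and $e\ge1$. Then $\Theta^\kappa\equiv\Theta^{\kappa'}\bmod p^e$ if and only if, for every $i$ with $k_i\ne k'_i$, we have $\min(k_i,k'_i)\ge e$ and the exponent of the group $(\Z/p^e)^\times$ divides $k_i-k'_i$.
\end{cor}

\begin{proof}
Take the matrix with first row $(x_1,x_2,\dots)$, entries $-1$ just below the diagonal, and zeros elsewhere. Its leading principal minor of size $j$ is $x_j$. So $m:\Lambda^\vee\to\Z_p^r$ is surjective. By Corollary \ref{families}, the congruence holds exactly when $\prod x_i^{k_i}\equiv\prod x_i^{k'_i}\bmod p^e$ on $\Z_p^r$. Setting all variables but one equal to $1$ shows that this is equivalent to $x^{k_i}\equiv x^{k'_i}\bmod p^e$ on $\Z_p$ for each $i$. The non-units give the first condition, and the units give the second.
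\end{proof}

\subsection{Primes with no ordinary points}
We now drop the hypothesis that $p$ is ordinary. Call $m_i$ \emph{stable} if $\lambda_i$ is fixed by every element of $\Gal(F/\Q_p)$ that preserves the simple factor containing $m_i$.

\begin{lem}\label{stable}
Every $m_i$ is stable, except possibly the generator of top degree in a factor of type $D_{2k}$ on whose Dynkin diagram the Galois stabilizer acts nontrivially. If $m_i$ is stable, there is an admissible $\fa_i$ with $m_i\in\Sym\fa_i^1$.
\end{lem}

\begin{proof}
The roots $\gamma_j$ belong to Kostant's cascade, and the longest Weyl element $w_0$ acts on the cascade by $-1$ \cite{Ko}. So $-w_0$ fixes $\lambda_i$. Outside type $D_{2k}$, the element $-w_0$ generates the group of diagram automorphisms. In type $D_{2k}$, the generators that are not of top degree have weights $\varepsilon_1+\dots+\varepsilon_{2j}$ with $j<k$. These are fixed by all diagram automorphisms.

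Now let $m_i$ be stable. Let $\mathfrak s$ be its simple factor, and let $\Gamma'$ be the stabilizer of $\mathfrak s$ in $\Gal(F/\Q_p)$. For $\tau\in\Gamma'$ we have $\langle\lambda_i,\tau\mu\rangle=\langle\lambda_i,\mu\rangle=\deg m_i$. Since $\tau\mu$ is minuscule, every root occurring in $m_i$ pairs to $1$ with $\tau\mu$. Hence $m_i\in\Sym\mathfrak b$, where
\[
\mathfrak b=\mathfrak s\cap\bigcap_{\tau\in\Gamma'}\tau(\fg^1).
\]
This subalgebra is abelian, $\Gamma'$-stable, and normalized by $Q$. It lies in $\fu_F$ because all conjugates of $\mu$ are dominant. Its distinct Galois conjugates lie in distinct simple factors, so their sum descends to an admissible $\fa_i$.
\end{proof}

The algebra $\fa_i$ need not be central in $\fu$. This is why we allowed all admissible subalgebras in Theorem \ref{disc}. The next estimate is a simple case of the $p$-adic Fourier theory used in \cite{ST,GvHH}.

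\begin{lem}\label{radius}
Let $\fa$ be admissible of dimension $d$. Let $\xi\in\Lambda^\vee$ and $\Omega=\xi+p^n\Lambda^\vee$. For $X\in\Lie H$ and $k\ge0$, we have $\|(X-\xi(X))^ke_\Omega\|\le p^{nd-nk}$ in $\cA$.
\end{lem}

\begin{proof}
We have $e_\Omega=p^{-nd}\sum_{a\in H[p^n](C)}\chi_\xi(a)^{-1}[a]$. Acting by translations, it sends $g\in\cO(H)$ to $p^{-nd}\chi_\xi\cdot(g'\circ[p^n])$. Here $g'\in\cO(H)$ is the trace of $\chi_\xi^{-1}g$ under the multiplication map $[p^n]$. Applying $(X-\xi(X))^k$ gives $p^{nk-nd}\chi_\xi\cdot((X^kg')\circ[p^n])$. Now evaluate at the origin.
\end{proof}

Let $\mathcal V$ be the closure, in the bounded functions on $\Ig$, of the nearly holomorphic forms that are invariant under $N_\mu$ and have level containing $J$. Renumber so that the stable generators are $m_1,\dots,m_{r'}$. Put $\Lambda_i=\log(J\cap\exp\fa_i)$, and scale $m_i$ to have maximum absolute value $1$ on $\Lambda_i^\vee$.

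\begin{thm}\label{nonordinary}
The operators $\Theta_i=m_i(\nabla)$, $1\le i\le r'$, extend to commuting bounded operators on $\mathcal V$. The assignment $x_i\mapsto\Theta_i$ extends uniquely to a continuous action on $\mathcal V$ of the algebra of locally $F$-analytic functions $\cO_F^{r'}\to C$.

In particular, every locally $F$-analytic weight $\chi=(\chi_i)_{i\le r'}$ defines an operator $\Theta^\chi$, which sends weight $w$ to weight $w\kappa_\chi$. If $\chi_i(x)=x^{k_i}$ with $k_i\ge0$, then $\Theta^\chi$ is the composite of $\Theta^\kappa$ with an idempotent Hecke operator independent of $\kappa$.
\end{thm}

\begin{proof}
The forms defining $\mathcal V$ are adapted to each pair $(\fa_i,\Lambda_i)$. They are preserved by the commuting operators $m_i(\nabla)$, since $m_i$ is $N_\mu$-invariant. These operators are bounded by Theorem \ref{action}.

Let $\Delta_j$ be the union of the closed discs of radius $p^{-j}$ centered at points of $\cO_F$. The locally analytic functions on $\cO_F$ form the direct limit of the algebras $\cO(\Delta_j)$. Polynomials are dense in $\cO(\Delta_j)$. Indeed, $\Delta_j$ is the Weierstrass domain defined by an upper bound on $|\prod_a(x-a)|$, where $a$ runs over representatives of $\cO_F/p^j$.

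Fix $i$ and $j$, and work in the algebra $\cA$ attached to $(\fa_i,\Lambda_i)$. The element $m_i-m_i(\xi)$ is a polynomial without constant term in the $X-\xi(X)$, for $X$ in a basis of $\Lie H$. Its coefficients are bounded independently of $\xi$. So by Lemma \ref{radius}, if $n$ is large, $(m_i-m_i(\xi))e_{\xi+p^n\Lambda_i^\vee}$ has spectral radius less than $p^{-j}$ for every $\xi$. Hence
\[
g\longmapsto\sum_{\xi\bmod p^n}\ \sum_{k\ge0}\frac{g^{(k)}(m_i(\xi))}{k!}\,(m_i-m_i(\xi))^k\,e_{\xi+p^n\Lambda_i^\vee}
\]
is a continuous homomorphism $\cO(\Delta_j)\to\cA$ that sends $x$ to $m_i$.

The resulting operators $g(\Theta_i)$ are limits of polynomials in $\Theta_i$. So they are independent of the choices, preserve $\mathcal V$, and commute for different $i$. Taking the completed tensor product over $i$ and the limit over $j$ gives the action and its uniqueness.

For $b\in T_0$, the identity $b\,g(\Theta_i)\,b^{-1}=g(\lambda_i(b)\Theta_i)$ holds for polynomials by \eqref{equiv}, and hence for all $g$. This gives the shift of weights. Finally, the displayed formula sends the characteristic function of $\cO_F^\times$ to the Hecke idempotent $e_\Omega$ with $\Omega=\{|m_i|=1\}$. The last assertion follows, with the product of these idempotents.
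\end{proof}

Under the hypothesis of Main Result \ref{MR3} we have $r'=r$ by Lemma \ref{stable}, so Theorem \ref{nonordinary} covers all symmetric weights.

\end{document}
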